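# The distribution of slopes of symplectic and orthogonal modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be the Hecke operator $T(p)$ on a definite symplectic group, or Kneser's $p$-neighbour operator on a definite orthogonal group, at a neat level prime to $p$. For groups quasi-split at the finite places, we prove that the slopes of $T$ have a limit distribution as the weight grows along any regular ray, and we compute it. The prime and the rank are arbitrary, and nothing is assumed about residual Galois representations. As a consequence, Gouvêa's bound, with the same constant $1/(p+1)$ as for elliptic modular forms, holds for almost all eigenforms.

## 1. Overview and background

Let $p$ be a prime and $F$ a totally real field with a place $\mathfrak p$ such that $F_{\mathfrak p}=\mathbf Q_p$. Let $\mathbf G/F$ be an inner form of $\mathrm{Sp}_{2r}$, $r\ge2$, or a special orthogonal group in at least five variables. We assume $\mathbf G$ is compact at the real places and split at $\mathfrak p$. Write $r$ for its rank, $d$ for the number of positive roots, $W$ for the Weyl group and $d_1,\dots,d_r$ for the degrees of $W$. Let $\xi$ be the minuscule coweight $(\frac12,\dots,\frac12)$ in the symplectic case and $(1,0,\dots,0)$ in the orthogonal case.

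In the building at $\mathfrak p$, the translates of $[0,\xi]$ by the adjoint group form a graph. Let $\mathcal X$ be the component of $0$. Fix a neat level $K\subset\mathbf G(\mathbf A_f^{\mathfrak p})$. Let $V=V_\lambda$ be an irreducible representation at the embedding $F\to\mathbf C_p$ given by $\mathfrak p$, and $Y$ an irreducible representation at the other embeddings. The space of modular forms is
$$\mathcal M=\{f:\mathcal X\times \mathbf G(\mathbf A_f^{\mathfrak p})/K\to V\otimes Y,\ \ \mathbf G(F)\text{-equivariant}\},\qquad Tf(x,g)=\sum_{x'\sim x}f(x',g).$$
Up to normalization, $T$ is $T(p)$ or Kneser's operator. The *slope* of an eigenvalue $t$ is $\langle\lambda,\xi\rangle+v_p(t)$.

We let $k\to\infty$, with $\lambda/k$ tending to a regular dominant $\lambda_\infty$ and with the highest weight of $Y$ of size $O(k)$. Let $\mathrm{DH}$ be the Duistermaat–Heckman probability density of $\lambda_\infty$, that is, the limit density of the weights of $V$ divided by $k$. For dominant $x$ put
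$$D(x)=\prod_{i=1}^r(p^{d_i}-1)\sum_{w\in W}\operatorname{sgn}(w)\,\mathrm{DH}(px-wx).\tag{1}$$
We shall see that $D$ is a probability density on the dominant chamber.

**Theorem 1.1.** *Suppose $\mathbf G$ is quasi-split at every finite place. If $\mathbf G$ is even orthogonal, suppose that the highest weight at each embedding has nonzero last coordinate. Then the slopes of $T$ on $\mathcal M$, divided by $k$, are equidistributed for the image of $D(x)\,dx$ under*
$$x\longmapsto\langle\lambda_\infty-(p-1)x,\ \xi\rangle .$$

Section 2 uses the Lang map to produce families of almost orthogonal vectors in $V$. Section 3 bounds from below a pairing attached to an edge of $\mathcal X$. In Section 4 we assemble an almost complete basis of $\mathcal M$. In Section 5 we use it to determine the elementary divisors of $T^n$ asymptotically, for $n=O(\log^2k)$. Up to that point the extra hypotheses of Theorem 1.1 are not needed. Section 6 passes from elementary divisors to eigenvalues by bounding the discriminant of the Hecke algebra.

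Section 6 uses Arthur's classification [A] in the form proved by Taïbi [T]. The auxiliary results assumed in [A] are the subject of the preprints [AG] and [HD]. Theorem 1.1 concerns the single operator $T$; we do not determine the joint law of all Hecke operators at $\mathfrak p$.

### 1.1. Motivating conjectures

Gouvêa [G] conjectured that almost all slopes of $T_p$ in weight $k$ are at most $(k-1)/(p+1)$, and observed that they appear to be uniformly distributed below that bound. Formula (1) for $\mathrm{SL}_2$, with $\lambda_\infty=1$, is constant on $[\frac1{p+1},\frac1{p-1}]$ and zero elsewhere. It therefore gives the uniform law on $[0,\frac1{p+1}]$.

Smithline [S] confirmed Gouvêa's bound for $p=3$, level one and $k=2\cdot3^{n+1}$, by finding the points where a Newton polygon meets a parabola below it. Bergdall and Pollack [BP] proved the distribution for their ghost series. Liu, Truong, Xiao and Zhao [LTXZ] deduced a version for modular forms when $p\ge11$ and the residual representation is reducible and very generic at $p$; see [Wa] for non-generic ghost theorems. These arguments are specific to $\mathrm{GL}_2(\mathbf Q_p)$. We know of no earlier limit law for symplectic or orthogonal groups of arbitrary rank.

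As in [S], our aim is to show that a polygon below the Newton polygon is sharp. Several tools are borrowed. Filtering invariants of $G(\mathbf F_p)$ through the Lang map appears in [BNP], and its relation with bounds on weights in [K]. Section 3 combines Enright's completion [E], the dynamical Weyl group [EV] and folded galleries [GL]. Lemma 6.1 is modelled on [DK] and [Br].

### 1.2. Norms on spaces of modular forms

Let $G/\mathbf Z_p$ be the split simply connected group with the root system of $\mathbf G$. Let $L$ be the centralizer of $\xi$ and $L'$ its derived group. Write $\omega_i$ for the fundamental weights and $\mu_i$ for the corresponding coordinates of a weight $\mu$. Let $o$ be the node with $\alpha_o(\xi)=1$, and put $\omega=\omega_o$.

A *lattice* is a finite free $\mathbf Z_p$-module with an algebraic group action. It defines a norm, and we extend scalars to $\mathbf C_p$ freely. Write $x_\tau$ for the component of $x$ of $\xi$-weight $\tau$. The words *homogeneous*, *top* and *bottom* refer to this grading. Put
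$$|x|_\pm=\max_\tau p^{\pm\tau/2}|x_\tau|.$$

Each point of the building gives a norm on $V$. At $0$ it is $|\cdot|$, and at the midpoint of $[0,\xi]$ it is $|\cdot|_+$. A $K$-stable lattice gives norms on $Y$ that are constant along $\mathcal X$. For $f\in\mathcal M$, let $\|f\|$ be the largest norm of a value $f(x)$ at $x$. Let $\|f\|_+$ be its largest norm at the midpoint of an edge leaving $x$.

The dual of $\mathcal M$ is the space of forms $g$ with values in $V^*\otimes Y^*$. We write $\|g\|_-$ for its midpoint norm. The number $\langle Tf,g\rangle$ is a sum over directed edges modulo $\mathbf G(F)$. Identify one edge with $[0,\xi]$. Let $x$ be the value of $f$ at its source and $p^\xi y$ the value of $g$ at its target. This edge contributes
$$\sum_\tau p^{-\tau}\langle x_\tau,y_{-\tau}\rangle.\tag{2}$$
Hence
$$|\langle Tf,g\rangle|\le\|f\|_+\|g\|_-.\tag{3}$$
We choose the identifications so that edges with a common source differ by $G(\mathbf Z_p)$. Every construction in Sections 2–5 is simply tensored with $Y$ or $Y^*$, so we omit that factor.

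### 1.3. Notations for lattices and singular values

Constants $C$ and implied constants are independent of $k$. Put $N=\dim\mathcal M$ and
$$\delta=\frac1{10d},\qquad E=k^{1/3},\qquad J=\lceil k^{1/2}\rceil,\qquad \kappa=\lceil k^{1-\delta}\rceil .$$
A map is *bounded* if its norm is at most $k^C$. It is *nearly isometric* if it changes every norm by a factor between $k^{-C}$ and $k^C$. We write $x\approx y$ if $|x-y|\le k^Cp^{-J}$.

The *singular values* of a map are the absolute values of its elementary divisors, in decreasing order. The product of the first $j$ is the norm of its $j$-th exterior power.

The *size* of a lattice is the largest length of one of its weights. It has *degree* at most $m$ if its matrix coefficients are integral polynomials of degree at most $m$ in fixed coordinates on the group. Let $\nabla(\mu)\subset V_\mu$ be the dual Weyl module, with highest weight vector $v_\mu$. The $\nabla(\mu)$ form a ring, and $\nabla(\mu)$ has degree $O(|\mu|)$; see [J]. We abbreviate $v_\omega$ to $v$. The projection onto $H$-invariants is written $\int_H$.

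**Lemma 1.2.** *Let $H$ be $G$, $L'$ or a root $\mathrm{SL}_2$. In an $H$-lattice of size $O(k)$, every subrepresentation is the image of a bounded equivariant projector. Two lattices in an irreducible representation of size $O(k)$, with the same highest weight vector, have norms within a factor $k^C$.*

*Proof.* Let $X$ have size $O(k)$. Take a sufficiently large power $q=O(k)$ of $p$, and put $\mathrm{St}=\nabla((q-1)\rho)$. This is also a Weyl module, and $X\otimes\mathrm{St}$ has a good filtration. So $H^1(H,X\otimes\operatorname{End}\mathrm{St})=0$. Taking the trace shows that $\operatorname{rank}\mathrm{St}\le q^d$ kills $H^1(H,X)$. Applied to extension classes, this gives the projectors.

In particular, the invariants of a lattice and of its dual pair perfectly up to $k^C$. Let $\varphi,\varphi'$ generate the equivariant maps in the two directions between the given lattices. Then $|\operatorname{tr}\varphi'\varphi|\ge k^{-C}$, and the second claim follows. ∎

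## 2. Vectors attached to the Lang map

Let $\Omega$ be the standard lattice in the symplectic case and the full spin lattice in the orthogonal case. Its $\xi$-weights are $\pm\frac12$. With $n_i=2\langle\omega_i,\xi\rangle$, there is a saturated irreducible sublattice $V_i\subset\Omega^{\otimes n_i}$ of highest weight $\omega_i$.

Define the linear map $\mathrm{Fr}:\Omega\to\mathrm{Sym}^p\Omega$ by $e\mapsto e^p$ on a weight basis, and extend it to tensor powers. Put
$$A_i=(\mathrm{Sym}^p\Omega)^{\otimes n_i},\qquad \theta_i=\sum_e\mathrm{Fr}(e)\otimes e^*\in A_i\otimes V_i^*,$$
where $e$ runs over a weight basis of $V_i$. The $p$-th power $v_{\omega_i}^p\in A_i$ is a highest weight vector congruent to $\mathrm{Fr}(v_{\omega_i})$ modulo $p$. Let $\psi_i$ be the top component of $\theta_i$, with $\mathrm{Fr}(v_{\omega_i})$ replaced by $v_{\omega_i}^p$. Its $\xi$-weight is $(p-1)\langle\omega_i,\xi\rangle$. For $\gamma\in G(\mathbf Z_p)$,
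$$\gamma\theta_i\equiv\theta_i\pmod p,\qquad |\gamma\theta_i-\psi_i|_+\le p^{-1/2}|\psi_i|_+.\tag{4}$$
Indeed, $\theta_i$ is an equivariant image of a tensor power of $\sum e^p\otimes e^*\in \mathrm{Sym}^p\Omega\otimes\Omega^*$. That vector is fixed by $\gamma$ modulo $p$. Its top weight is $\frac{p-1}2$, and no weight of its lattice exceeds $\frac{p+1}2$.

Let $H=G$ or $L'$, and let $\Lambda(g)=g\,\mathrm{Frob}(g)^{-1}$ be the Lang map of $H_{\mathbf F_p}$. Call $u_i\in A_i\otimes V_i^*$ a *Lang vector* for $H$ if
$$gu_i\equiv(1\otimes\Lambda(g))u_i\pmod p$$
as functions of $g\in H$. The $G(\mathbf Z_p)$-translates of $\theta_i$ are Lang vectors for $G$. The $L'(\mathbf Z_p)$-translates of $\psi_i$ are Lang vectors for $L'$.

For dominant $\mu$ we form the product
$$u^\mu=\prod u_i^{\mu_i}\in A^\mu\otimes B^\mu,\qquad A^\mu=\bigotimes\mathrm{Sym}^{\mu_i}A_i,\quad B^\mu=\nabla(-w_0\mu)\subset V_\mu^*.$$
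Primes on $\theta,\psi,u,v,A,B$ denote the same objects for the opposite Borel subgroup and $-\xi$. Thus $B'^{\mu}\subset V_\mu$.

**Lemma 2.1.**

(a) *Let $u_i,u_i'$ be Lang vectors for $H$, let $\mu,\mu'=O(k)$, and let $h$ be an integral vector in a lattice of degree at most $m$, where $J\le m=O(k)$. Then $\int_H u^\mu\otimes u'^{\mu'}\otimes h$ is $\approx$ its projection to the $H$-isotypic parts of $B^\mu\otimes B'^{\mu'}$ of size $O(m)$.*

(b) *Let $(H,u')$ be $(G,\theta')$ or $(L',\psi')$, and let $x\in V$. There are $\mu'=O(k)$ and a homogeneous integral vector $h'$ in a $G$-lattice of degree $O(J)$ such that*
$$\Big|\int_H x\otimes u'^{\mu'}\otimes h'\Big|\ge k^{-C}|x|.$$

For the Lang vectors listed above, (a) shows that the integral is $\approx0$ unless $\mu$ and $\mu'$, as weights of $H$, differ by $O(m)$.

*Proof.* Let $\mathcal O^\dagger$ be the weak completion of the coordinate ring of $H$. Say that a function has degree $O(m)$ if it is $\sum p^if_i$ with $f_i$ integral and $\deg f_i=O(m+i)$. By Lemma 1.2, the Haar functional $\int$ extends to $\mathcal O^\dagger$ and is bounded on functions of degree $O(k)$.

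By [MW], $\Lambda$ lifts to a finite étale endomorphism of $\mathcal O^\dagger$, and the trace $\Lambda_*$ on differential forms commutes with the exterior derivative. Fix polynomial generators $q_j$ of $\mathcal O^\dagger$ over $\Lambda^*\mathcal O^\dagger$. Each coordinate acts on them through a fixed matrix. Hence every function of degree $O(m)$ has the form
$$\sum_jq_j\cdot(f_j\circ\Lambda),\qquad \deg f_j=O(m).\tag{5}$$

Let $dg$ be an invariant volume form. Up to a scalar, $\int$ is the only functional on polynomial top forms that kills the exact ones. So $\int\circ\Lambda_*$ is a multiple of $\int$. The multiple is nonzero because $\Lambda_*\Lambda^*=\deg\Lambda$. With (5), it follows that for $q$ of degree $O(m)$,
$$\int q\cdot(f\circ\Lambda)=\int q^\natural f\quad\text{for all }f,\tag{6}$$
where $q^\natural$ is a fixed constant times a function of degree $O(m)$.

(a) Write $gu_i=(1\otimes\Lambda(g))(u_i+pz_i(g))$, and likewise for $u'_i$. Expanding the powers gives
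$$g(u^\mu\otimes u'^{\mu'}\otimes h)=\sum_z q_z(g)\,(1\otimes\Lambda(g))z .$$
Here $z$ runs over a basis, the $q_z$ have degree $O(m)$, and $\Lambda(g)$ acts only on $B^\mu\otimes B'^{\mu'}$. Apply (6) and truncate $q_z^\natural$ modulo $p^J$. Schur orthogonality gives the claim.

(b) Some irreducible character $\chi$ satisfies $|\int\chi(g)gx|\ge|x|$. Write $\chi$ as in (5), truncate the $f_j$ modulo $p^J$, and decompose them by Peter–Weyl.

Regard $u'^\mu$ as a map from an irreducible representation of $H$ to $A'^\mu$. It is nearly isometric, by Lemma 1.2 and because $\mathrm{Fr}$ is a split injection. So each Peter–Weyl component is a bounded combination of coordinates of some $g\mapsto(1\otimes g)u'^\mu$. Therefore, for some $j$ and $\mu$,
$$\Big|\int q_j(g)\,gx\otimes(1\otimes\Lambda(g))u'^\mu\Big|\ge k^{-C}|x|.$$
Put $\mu'_i=\max(\mu_i-J,0)$. Modulo $p^J$ we have $(1\otimes\Lambda(g))u'^\mu\equiv g(u'^{\mu'}z(g))$, where $z$ is a polynomial of degree $O(J)$ with values in $A'^{\mu-\mu'}\otimes B'^{\mu-\mu'}$. Each coordinate of $q_jz$ is a matrix coefficient of an integral vector in a $G$-lattice of degree $O(J)$. Tensor that vector with the corresponding basis vector. A homogeneous component of one of these tensors serves as $h'$. ∎

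## 3. Pairing invariants across an edge

Let $X$ be a $G$-lattice, let $a,b$ be dominant, and let $c\in(V_a^*\otimes V_b\otimes X)^G$. Write $V_a^L$ for the top piece of $V_a$, an irreducible representation of $L$. Let $c^\flat$ be the component of $c$ in
$$\mathcal I=\big((V_a^L)^*\otimes V_b^L\otimes X\big)^L .$$
Let $\langle c\rangle\in X[a-b]$ be the coefficient of $v_a^*\otimes v_b$. By [PRV], $c\mapsto\langle c\rangle$ is an isomorphism onto
$$\{x\in X[a-b]: f_j^{a_j+1}x=0\ \ \forall j\}=\{x\in X[a-b]: e_j^{b_j+1}x=0\ \ \forall j\}.\tag{7}$$
The vector $v_a\otimes v_b^*$ generates the tensor product of the Weyl modules. So when all sizes are $O(k)$, the norms of $c$, $c^\flat$ and $\langle c\rangle$ agree up to $k^C$.

The space $\mathcal I$ is unchanged when $\kappa\omega$ is added to both $a$ and $b$.

**Proposition 3.1.** *Let $a,b,X$ have size $O(k)$, and suppose every coordinate of $a+\rho$ is divisible by $2\kappa$. Regard $c^\flat$ as a vector in $V^*_{a+\kappa\omega}\otimes V_{b+\kappa\omega}\otimes X$. Then, for large $k$,*
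$$\Big|\int_Gc^\flat\Big|\ge p^{-E}|c|.$$

### 3.1. Crossing one wall

The affine Lie algebra of $\mathfrak g$ acts on $X$ by evaluation at $1$. Let $\mathbf a,\mathbf b$ be the affine weights of level $-\kappa$ with finite parts $a+\rho$ and $b+\rho$. Let $A_0$ be the fundamental alcove. For an alcove $A=wA_0$, let $M(A)$ be the Verma module with $\rho$-shifted highest weight $w^{-1}\mathbf a$.

Identify weights and coweights so that long roots have square length $2$. Then $\xi=\omega$, and $O=-(a+\rho)/\kappa$ is a special point. Call the wall $i$ of $A$ *outward* or *inward* according as $\langle w^{-1}\mathbf a,\alpha_i^\vee\rangle$ is negative or positive. This says that crossing it leads away from $O$ or toward $O$.

Write $As$ for the adjacent alcove and $n'=|\langle w^{-1}\mathbf a,\alpha_i^\vee\rangle|$. Of $M(A)$ and $M(As)$, the one nearer to $O$ is contained in the other. Its generator is $f_i^{(n')}$ times the generator of the larger one.

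For a second alcove $B=w'A_0$, let $\chi_B$ be the character with $\rho$-shifted weight $w'^{-1}\mathbf b$. Put
$$\mathcal H(M,B)=\operatorname{Hom}_{\hat{\mathfrak b}^-}(M,X\otimes\chi_B).$$
Evaluation at the generator identifies $\mathcal H(M(A),B)$ with a weight space of $X$, and so gives it a norm. Assume $n=-\langle w'^{-1}\mathbf b,\alpha_i^\vee\rangle>0$ and $n,n'=O(k)$.

**Lemma 3.2.**

(a) *There is a map $y:\mathcal H(M,Bs)\to\mathcal H(M,B)$, natural in $M$. For $M=M(A)$ it is nearly isometric unless the wall $i$ of $A$ is inward.*

(b) *If the wall is inward, restriction $\mathcal H(M(A),B)\to\mathcal H(M(As),B)$ is nearly isometric and has the same image as $y$.*

(c) *If the wall is outward, there is a bounded map $\beta:\mathcal H(M(A),B)\to\mathcal H(M(As),Bs)$, and every $x$ is within $k^C|\beta x|$ of the image of $y$. The homomorphism $\beta x$ vanishes on $M(A)$.*

(d) *Let $M(A)\subset M(\tilde A)$, with the wall $i$ of $A$ outward. If the wall $i$ of $\tilde A$ is outward, $\beta$ commutes with restriction. Otherwise $\beta$ kills every restriction from $M(\tilde A)$.*

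*Proof.* Let $M_{\pm n}$ be the Verma modules of shifted weight $\pm n$ for the $i$-th $\mathfrak{sl}_2$. By Frobenius reciprocity, $\mathcal H(M,B)$ and $\mathcal H(M,Bs)$ consist of the maps from $M$ to $X\otimes M_{-n}$ and to $X\otimes M_n^\vee$ that are equivariant for $\hat{\mathfrak b}^-$ and $e_i$. The surjection $M_n^\vee\to M_{-n}$ defines $y$. On weight spaces it is $\pm e_i^{(n)}$.

To define $\beta$, invert $f_i$ and take the vectors on which $e_i$ is nilpotent. This is Enright's completion [E]. It takes $X\otimes M_{-n}$ to $X\otimes M_n$. It takes $M(A)$ to $M(As)$ if the wall is outward, and fixes $M(A)$ otherwise. Follow it by $M_n\to M_n^\vee$, which kills $M_{-n}$. This gives (d) and the last assertion of (c).

For the estimates, split $X$ into $\mathfrak{sl}_2$-strings by Lemma 1.2. In divided power bases, $e_i^{(n)}$ and $f_i^{(n')}$ act by binomial coefficients. A nonzero binomial coefficient with entries $O(k)$ has absolute value at least $k^{-C}$. This gives (a) and (b).

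On a string of highest weight $m$,
$$\beta=\pm\binom{n-1}{t}\Big/\binom{n'+t}{t},\qquad t=\frac{m+n-n'}2 .$$
For large $n$ this is the inverse of the operator computed in [EV, §3]. For fixed $n-n'$, both sides are rational in $n$, so the formula holds in general. It vanishes exactly when $m\ge n+n'$, that is, on the image of $y$. This proves (c). ∎

### 3.2. Proof of Proposition 3.1

Let $B_0=A_0,B_1,\dots$ be the gallery along a generic ray of direction $\rho^\vee$. Every crossing has $n>0$. The gallery crosses the wall $\alpha_o=1$ at a step $t_0=O(1)$. Let $\beta_*$ be the composite of the first $t_0$ maps $\beta$, taken with $A=B$ at each step.

**Claim 1.** $|\beta_*\langle c\rangle|\le k^C|\int_Gc^\flat|$.

Let $\mathcal I_0$ be the kernel of $\int_G$ on $\mathcal I$. Restriction of $G$-invariant functionals to $\mathcal I$ is nearly isometric, so $c^\flat$ lies within $k^C|\int_G c^\flat|$ of $\mathcal I_0$. It suffices to show that $\beta_*$ kills $\langle\mathcal I_0\rangle$.

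Let $\mathfrak u\subset\mathfrak g$ be the part of $\xi$-weight one. Put $m=a_o+\kappa+1$ and $\tilde a=a-m\alpha_o$. A functional on $\mathcal I$ comes from a $G$-invariant one exactly when it satisfies the relation defining $V^*_{a+\kappa\omega}$ as a quotient of its generalized Verma module. Transposing that relation, $\mathcal I_0$ is the image of the map induced by a nonzero $L$-homomorphism
$$V_a^L\to\mathrm{Sym}^m\mathfrak u\otimes V^L_{\tilde a}.$$
This homomorphism is unique up to a scalar, because the weight $m\alpha_o$ occurs once in $\mathrm{Sym}^m\mathfrak u$.

The affine nodes other than $o$ generate a copy of $\mathfrak g$, attached to the vertex $\xi$. Its negative nilradical relative to $L$ acts through $\mathfrak u$, and $\mathbf a$ restricts to $a+\rho+\kappa\omega$ on it. For this copy, the standard map between the generalized Verma modules of $a$ and $\tilde a$ is nonzero, since their Weyl group elements differ in length by one [Le]. By uniqueness it gives the homomorphism above.

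Hence every element of $\langle\mathcal I_0\rangle$ extends to $M(\tilde A_0)\supset M(A_0)$, where $\tilde A_0$ is the reflection of $A_0$ in the wall $\alpha_o=1$. Move $\tilde A$ along the reflected gallery. At step $t_0$ at the latest, its wall is not outward. Lemma 3.2(d) proves Claim 1.

Let $\ell=C k/\kappa$ with $C$ large, and put $Q_f=\ell^{2(d+1-f)}$ for $0\le f\le d$.

**Claim 2.** $|\beta_*\langle c\rangle|\ge k^{-t_0Q_0}|\langle c\rangle|$.

Since $Q_0\log k=o(E)$, the two claims imply the proposition.

To prove Claim 2, start with $A=A_0$ and $x=\langle c\rangle\ne0$ in $\mathcal H(M(A),B_0)$. Move $B$ along its gallery. When $B$ crosses its wall $i$, update $A$ and $x$ as follows, where $f$ counts the folds made so far.

* *Advance.* If the wall $i$ of $A$ is outward and $|\beta x|\ge k^{-Q_f}|x|$, replace $(A,x)$ by $(As,\beta x)$.
* *Fold.* If the wall is outward and $|\beta x|<k^{-Q_f}|x|$, keep $A$. Move $x$ into the image of $y$ by Lemma 3.2(c), and apply $y^{-1}$.
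* *Retreat.* If the wall is inward, replace $A$ by $As$, restrict $x$, and apply $y^{-1}$.

Put $N_j(A)=\lfloor\alpha_j(A)-\alpha_j(O)\rfloor$ for $1\le j\le r$. These integers are positive at the start. Stop as soon as one of them is zero. Until then, no wall of $A$ contains $O$.

If Claim 2 fails, a fold occurs in the first $t_0$ steps. At any time $A$ is the image of $B$ under an affine Weyl group element, with linear part $w$. A fold replaces $w$ by $ws_\gamma$ with $\gamma>0$ and $w\gamma>0$, which increases its length. So there are at most $d$ folds. After the first one, $A$ always moves in a direction $w\rho^\vee$ with $w\neq1$, along which some $N_j$ decreases linearly. The process therefore stops within $\ell$ steps.

We obtain a contradiction by carrying along the relations (7). For each $j$ we maintain an alcove $A^j$ and an inclusion $M(A^j)\subset M(A)$, with generator $z_j$, such that

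> $(*)$ $A^j$ is obtained from $A$ by reflections in walls parallel to $\ker\alpha_j$, and $0\le N_j(A^j)\le N_j(A)$.

Initially $A^j=s_jA_0$, and $x(z_j)=0$ by (7). There are three cases for a step of type $i$.

1. The wall $i$ of $A$ is not parallel to $\ker\alpha_j$. Then it is outward for $A^j$ or inward for $A^j$ exactly as it is for $A$. Indeed, $s_j$ permutes the other positive roots, and $N_l(A^j)\ge N_l(A)\ge1$ for $l\ne j$. Let $A^j$ make the same move as $A$.
2. The wall is parallel and $A$ advances. Take the old $A$ as the new $A^j$. Then $x(z_j)=0$ by Lemma 3.2(c).
3. The wall is parallel and $A$ folds or retreats. Replace $A^j$ by $A^js$ if its wall $i$ is inward, and keep it otherwise.

Each case preserves $(*)$. The inclusion persists in an advance by completion. It persists in a retreat because $M(A)/M(As)$ is integrable for the $i$-th $\mathfrak{sl}_2$, and so has no singular vector of negative weight.

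Write $z_j$ as an element of $U(\hat{\mathfrak n}^-)$ applied to the generator of $M(A)$. Let $\bar z_j$ be the image of that element in $U(\mathfrak g)$, normed by Kostant's integral form. A step either resets $\bar z_j$ to a divided power of a root vector, or multiplies or divides it on either side by such a power. Order a Poincaré–Birkhoff–Witt basis with that root first or last. These operations then multiply coefficients by binomial coefficients or their inverses. Hence
$$k^{-C\ell}\le|\bar z_j|\le k^{C\ell}.\tag{8}$$

Put $\varepsilon=\max_j|x(z_j)|/|x|$. It is zero until the first fold. By Lemma 3.2, a retreat multiplies it by at most $k^C$, and an advance by at most $k^{C+Q_f}$. By (8), a fold replaces it by at most $k^C\varepsilon+k^{C\ell-Q_f}$. So at the end
$$\varepsilon\le\max_{f<d}k^{C\ell+\ell Q_{f+1}-Q_f}\le k^{-\ell^2}.$$

But at the end some $N_j(A)$ is zero, and $(*)$ forces $A^j=A$. Then $z_j$ is a scalar multiple of the generator, and (8) gives $\varepsilon\ge k^{-C\ell}$. This is a contradiction for large $k$. ∎

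## 4. An almost complete basis of modular forms

### 4.1. Vectors concentrated on one edge

In this section $u_i=\gamma\psi_i$ for some $\gamma\in L'(\mathbf Z_p)$.

**Lemma 4.1.** *Let $t=\varphi(u^\mu\otimes h\otimes v^m)\in V$ have weight $\tau$. Here $\varphi$ is a bounded $G$-map, $h$ is homogeneous and integral in a lattice of degree at most $m_1$, and $m_1\ge J$. If $m\ge Cm_1$, there is $\tilde t\in V$, linear in $\varphi$, with*
$$|\tilde t-t|_+\le k^Cp^{\tau/2-J},\qquad|g^{-1}\tilde t|_+\le k^Cp^{\tau/2-J}$$
*for every $g\in G(\mathbf Z_p)$ that moves $[0,\xi]$. It is the image under a bounded $G$-map of $\theta^{\mu-O(J)}\otimes\tilde h$, with $\tilde h$ integral of degree $O(m)$. The primed statement holds in $V^*$.*

*Proof.* Write $u_i=\theta_i+z_i$. Expand $u^\mu$, and discard the terms containing some $z_i$ more than $2J$ times. By (4), the relative error in $|\cdot|_+$ is at most $p^{-J}$. What remains is $\theta^{\mu-O(J)}h_1$, with $h_1$ integral of degree $O(J)$.

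Choose representatives $g$ for the edges at $0$, including $g=1$. They give points of a partial flag scheme that are distinct modulo $p$. So for a fixed $m_0$ there is $s\in\nabla(m_0\omega)$ such that $g^{-1}s$ has top coefficient $1$ for $g=1$ and $0$ otherwise. Replace $v^m$ by
$$\tilde v=v^{m-m_0(2R-1)}\sum_{j\ge R}\binom{2R-1}{j}s^j(v^{m_0}-s)^{2R-1-j}.$$
The weights of $\tilde v-v^m$, and of $g^{-1}\tilde v$ for $g\neq1$, lie at least $R$ below the top.

At the other edges, the powers of $\theta$ keep their norm by (4), and $h_1\otimes h$ gains at most $p^{O(m_1)}$. Take $R$ to be a large multiple of $m_1$, and put $\tilde t=\varphi(\theta^{\mu-O(J)}h_1\otimes h\otimes\tilde v)$. ∎

Put $\kappa_1=C_1\kappa$, where $C_1$ is a large integer.

**Lemma 4.2.** *Let $s\in V$ be a sum of vectors $\varphi(u^\mu\otimes h\otimes v^{\kappa_1})$ of the same weight $\tau$, with $\varphi$ a bounded $G$-map, $\mu=O(k)$, and $h$ homogeneous and integral of degree $O(J)$. If $|s|\ge p^{-E}$, there is $t\in V^*$ of weight $-\tau$, satisfying the primed hypotheses of Lemma 4.1, with $|\langle s,t\rangle|\ge p^{-3E}$.*

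*Proof.* Apply Lemma 2.1(b) to $L'$ and $s$. This gives $\mu'$ and $h'$, the latter in a lattice $U'$. The vectors $v,v',\psi'_o$ are $L'$-invariant. By Lemma 2.1(a), only summands with $\mu_i=\mu_i'+O(J)$ for all $i\ne o$ matter. As they have the same weight, their coordinates $\mu_o$ agree up to $O(J)$. Fix one such $\mu_o$.

Let $b$ be $\mu'$ with its $o$-th coordinate replaced by $\mu_o+C_2J$, where $C_2$ is large. Choose $m$ so that
$$c=\int_{L'}s\otimes\psi'^{\,b+\kappa\omega}\otimes h'\otimes v'^m$$
has weight zero. The weight of a homogeneous $L'$-invariant is a multiple of $\omega$, so $m$ is an integer. Comparing weights gives $m=\kappa_1-(p-1)\kappa+O(J)$.

Project $A'^{\,b+\kappa\omega}\otimes V^*_{m\omega}$ onto a suitable irreducible summand $V^*_{a+\kappa\omega}$, by a bounded map. We obtain
$$c\in\big((V_a^L)^*\otimes V_b^L\otimes X\big)^L,\qquad X=V\otimes U',\qquad |c|\ge k^{-C}p^{-E}.$$

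We claim that $c\approx c_0^\flat$ for some $c_0\in(V_a^*\otimes V_b\otimes X)^G$. Let $P,P^-$ be the parabolic subgroups attached to $\pm\xi$. For $L$-dominant $\alpha,\alpha'$, let $\mathcal E(\alpha,\alpha')$ be the homogeneous bundle on $G/P\times G/P^-$ with fibre $(V^L_\alpha)^*\otimes V^L_{\alpha'}$. Its space of sections is $V_\alpha^*\otimes V_{\alpha'}$, or zero if a weight is not dominant. An $L$-invariant in the fibre, with coefficients in a $G$-representation, is an invariant section over the open orbit $G/L$. It has the form $c_0^\flat$ exactly when that section extends.

Consider the contribution to $c$ of one summand of $s$, with $h\in U$. It is the contraction of $\varphi$, which is a global section, with an invariant section $Z$ over $G/L$. The section $Z$ takes values in $U\otimes U'$ tensored with a sum of bundles $\mathcal E(\alpha,\alpha')$, where $V^L_{\alpha'}\subset(V_\mu^L)^*\otimes V_b^L$.

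By Lemma 2.1(a), up to $\approx$ we may keep only the parts with $\alpha'_i=O(J)$ for $i\ne o$. Since $\langle\alpha',\xi\rangle=\langle b-\mu,\xi\rangle$, these parts have $\alpha'_o=C_2J+O(J)$. Now $U\otimes U'$ has size $O(J)$, so for large $C_2$ the condition (7) at the node $o$ is automatic. At the other nodes it follows from $L$-invariance. Thus these parts of $Z$ extend, and the claim follows.

Choose a dominant $\eta=O(\kappa)$ such that the coordinates of $a+\eta+\rho$ are divisible by $2\kappa$. Multiply $c_0$ by the canonical invariant of $V_\eta^*\otimes V_\eta$, using $V_a^*\otimes V_\eta^*\to V^*_{a+\eta}$. The result $c_1$ has $\langle c_1\rangle=\langle c_0\rangle\otimes v_\eta$. Also $c_1^\flat\approx c\,\iota$, where $\iota$ is the canonical element of $(V_\eta^L)^*\otimes V^L_\eta$.

By Proposition 3.1, some integral $G$-invariant functional takes a value of norm at least $k^{-C}p^{-2E}$ on $c\,\iota$. That value is $\langle s,t\rangle$, where
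$$t=\varphi'(\psi'^{\,b+\kappa\omega}\otimes h'\otimes\iota\otimes v'^m)$$
and $\varphi'$ is a bounded $G$-map. The degree of $h'\otimes\iota$ is $O(\kappa)$, independently of $C_1$. So Lemma 4.1 applies once $C_1$ is large. ∎

### 4.2. Counting the vectors

Choose representatives $\gamma\in L'(\mathbf Z_p)$ for the $\mathbf F_p$-points of the flag scheme of $L'$. As in Lemma 4.1, there are a fixed dominant $\zeta$ and vectors $h_\gamma$ in the top piece of $\nabla(\zeta)$ such that $\gamma'^{-1}h_\gamma$ has highest weight coefficient $1$ if $\gamma'=\gamma$ and $0$ otherwise. Let $R$ be a large multiple of $J$.

Let $\nu$ be a weight of $V$ whose coordinates all exceed $2\kappa_1$. Write
$$\nu=(p-1)\mu+\kappa_1\omega+R\zeta+\eta,\qquad 0\le\eta_i<p-1,$$
and put $\mathcal E_\nu=\operatorname{Hom}_G(V_{\nu+\mu}\otimes V_\mu^*,V)$. For $\varphi\in\mathcal E_\nu$ define
$$s_\gamma(\varphi)=\varphi\big((\gamma\psi)^\mu\otimes h_\gamma^R\otimes\gamma v_\eta\otimes v^{\kappa_1}\big),$$
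where all factors except $B^\mu$ are first projected to their Cartan component $V_{\nu+\mu}$. This vector has $\xi$-weight $\langle\nu,\xi\rangle$.

Let $\mathcal C$ be the orthogonal sum of the $\mathcal E_\nu$ over all $\nu$, all $\gamma$, and all directed edges $e$ modulo $\mathbf G(F)$. Let $\mathcal C_{e,\tau}$ be the part with edge $e$ and $\langle\nu,\xi\rangle=\tau$. The $s_\gamma$ define maps $s:\mathcal C_{e,\tau}\to V$. Apply Lemma 4.1 to each $s_\gamma(\varphi)$ and place the result at the source of $e$. This gives a bounded map $\sigma:\mathcal C\to\mathcal M$.

**Proposition 4.3.**

(a) *We have $\dim\mathcal C=(1+O(k^{-\delta}))N$. The weights $\tau$ of $\mathcal C$, divided by $k$, are equidistributed for the image of $D(x)\,dx$ under $x\mapsto(p-1)\langle x,\xi\rangle$.*

(b) *There is a subspace $\mathcal C^\circ$ of codimension $O(k^{-\delta}N)$ on which*
$$|s(c_{e,\tau})|\ge p^{-E}|c_{e,\tau}|,\qquad \|\sigma c\|\ge p^{-E}|c|,\qquad p^{-E}|c|_+\le\|\sigma c\|_+\le k^C|c|_+ .$$

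*Proof.* (a) Let $m_\lambda$ be the weight multiplicity function of $V$. By the Brauer–Klimyk formula,
$$\dim\mathcal E_\nu=\sum_w\operatorname{sgn}(w)\,m_\lambda\big(\nu+(1-w)(\mu+\rho)\big).$$
With $x=\nu/(p-1)$, the argument of $m_\lambda$ is $px-wx+O(\kappa)$. Our root system has no factor $A_1$. So Kostant's formula shows that $m_\lambda$ is a Lipschitz piecewise polynomial, homogeneous of degree $d-r$, up to $O(k^{d-r-1})$. After normalization this polynomial is the Duistermaat–Heckman density.

At each vertex, the number of pairs $(e,\gamma)$ is the number of $\mathbf F_p$-points of the flag variety of $G$, namely $\prod(p^{d_i}-1)/(p-1)^r$. Replacing sums by integrals therefore gives the density (1), with relative error $O(\kappa/k)$ in the total mass. In particular $D\ge0$.

The alternating sum in (1) is $W$-invariant. Its integral over the dominant chamber is
$$\frac1{|W|}\sum_w\frac{\operatorname{sgn}(w)}{\det(p-w)}=\prod_i\frac1{p^{d_i}-1},$$
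by Molien's formula for anti-invariant polynomials. So the total mass is one.

(b) Consider the components of $\gamma'^{-1}s_\gamma(\varphi)$ in weights whose height is at least that of $\nu$. If $\gamma'=\gamma$, the only one is $\langle\varphi\rangle$, in weight $\nu$.

If $\gamma'\ne\gamma$, the factor $(\gamma'^{-1}h_\gamma)^R$ lowers the height by at least $R$. Since $\gamma'^{-1}\gamma\psi_i\equiv\psi_i\pmod p$, regaining that height costs a factor $p^{R/C}$. So these components are $\approx0$ for $|\varphi|\le1$.

Now apply a bounded left inverse of $\varphi\mapsto\langle\varphi\rangle$ to each component $(\gamma',\nu')$. The composite with $s$ is $\approx$ a unipotent triangular matrix with bounded entries. By Lemma 4.1 the same holds for $\sigma$, when indices are ordered first by $\tau$ and then by height.

Such a matrix has determinant one. Hence only a fraction $O(\log k/E)$ of its singular values lie below $p^{-E/2}$. This gives the first two inequalities on a subspace of the stated codimension. The third follows from the first and Lemma 4.1. ∎

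## 5. Bounding the powers of $T$

For $f\ne0$ put $\operatorname{wt}f=2\log_p(\|f\|_+/\|f\|)$.

**Lemma 5.1.** *If $f\neq0$ and $Tf$ both lie in $\sigma\mathcal C^\circ$, then*
$$\|Tf\|\ge p^{\operatorname{wt}f-O(\kappa)}\|f\|,\qquad\operatorname{wt}Tf\ge\operatorname{wt}f-O(\kappa).$$

*Proof.* Write $f=\sigma c$. Choose $(e,\tau)$ at which $|c|_+$ is attained, and scale so that $|c_{e,\tau}|=1$. By Proposition 4.3, $\|f\|_+\le k^Cp^{\tau/2}$ and $\operatorname{wt}f\le\tau+O(E)$.

Apply Lemma 4.2 to $s(c_{e,\tau})$. Let $g$ be the dual form with value $\tilde t$ at the target of $e$ and zero at the other vertex orbits. Then $\|g\|\le k^C$. By (2) and Lemma 4.1, $\langle Tf,g\rangle$ has a main term of norm at least $p^{\tau-3E}$ and an error of norm at most $k^Cp^{\tau-J}$. Hence
$$\|Tf\|\ge p^{\operatorname{wt}f/2-O(E)}\|f\|_+.\tag{9}$$
This is the first assertion.

Now rescale so that $\|Tf\|=1$, and write $Tf=\sigma c'$. Then $|c'|\le p^E$, and the components of $c'$ with $\tau>\operatorname{wt}Tf+3J$ have norm at most $p^{-J}$. At a vertex where $\|Tf\|$ is attained, Lemma 2.1(b) gives $g=\varphi'(\theta'^{\mu'}\otimes h')$, with $\varphi'$ bounded, such that $|\langle Tf,g\rangle|\ge k^{-C}$.

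The summands of $\sigma c'$ are built from Lang vectors for $G$ and vectors of degree $O(\kappa)$. So Lemma 2.1(a) shows that $\mu'=\mu+O(\kappa)$ for some summand with $\tau\le\operatorname{wt}Tf+3J$. Therefore
$$(p-1)\langle\mu',\xi\rangle\le\operatorname{wt}Tf+O(\kappa).$$
The primed form of (4) gives $\|g\|_-\le p^{\operatorname{wt}Tf/2+O(\kappa)}$. By (3),
$$\|Tf\|\le p^{\operatorname{wt}Tf/2+O(\kappa)}\|f\|_+.$$
Comparison with (9) gives the second assertion. ∎

Let $\tau_1\ge\tau_2\ge\cdots$ be the weights of $\mathcal C$, with multiplicity.

**Proposition 5.2.** *Fix $\epsilon>0$. Uniformly for $j\le(1-\epsilon)N$ and $1\le n=O(\log^2k)$:*

(a) $\log_p\|\wedge^jT\|\le\tau_1+\dots+\tau_j+o(kN)$;

(b) *the $j$-th singular value of $T^n$ is at least $p^{\,n(\tau_{j+o(N)}-o(k))}$.*

*Proof.* (a) On $\sigma(\mathcal C^\circ\cap\mathcal C_{\le\tau})$ we have $\operatorname{wt}\le\tau+O(E)$. So the identity map from $\|\cdot\|$ to $\|\cdot\|_+$ has at most $\dim\mathcal C_{>\tau}+o(N)$ singular values above $p^{\tau/2+O(E)}$. None of them exceeds $p^{O(k)}$. The primed construction gives the same bounds on the dual space. Now apply (3).

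(b) Consider the $f\in\sigma(\mathcal C^\circ\cap\mathcal C_{\ge\tau})$ such that $Tf,\dots,T^nf\in\sigma\mathcal C^\circ$. They form a space of dimension at least $\dim\mathcal C_{\ge\tau}-O(nk^{-\delta}N)$, and they satisfy $\operatorname{wt}f\ge\tau-O(E)$. By Lemma 5.1,
$$\|T^nf\|\ge p^{\,n\tau-O(n^2\kappa)}\|f\|.$$
Since $nk^{-\delta}=o(1)$ and $n\kappa=o(k)$, this proves (b). ∎

## 6. The bound on the Newton polygon is asymptotically sharp

Assume now the hypotheses of Theorem 1.1, and fix $\mathbf C_p\simeq\mathbf C$. By [A] and [T], we have $\mathcal M=\bigoplus\mathcal M_\Pi$. Here $\Pi=\boxplus\,\pi_a[n_a]$ is a parameter on a fixed general linear group, the $\pi_a$ are self-dual and cuspidal, and the pairs $(\pi_a,n_a)$ are distinct. Local components lie in the packets of $\Pi$.

In particular $\Pi$ determines the Satake parameters, up to the outer automorphism in the even orthogonal case. Hence $T^2$ is a scalar on $\mathcal M_\Pi$. We use $T^2$ because, in the symplectic case, $T$ exchanges two kinds of vertices.

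Call $\Pi$ *generic* if every $n_a$ is $1$. Its constituents are then regular algebraic up to twist. So they are tempered, by [C] and quadratic base change. Their analytic conductors are at most $k^C$, because a fixed level meets only finitely many Bernstein components. Let $\mathcal M^{\rm gen}$ be the sum of the generic $\mathcal M_\Pi$.

At a fixed good prime $\mathfrak l$, a parameter is non-generic exactly when two of its Satake eigenvalues have ratio $\mathrm N\mathfrak l$. This condition is closed, is Galois invariant, and has Plancherel measure zero. The trace of a fixed Hecke operator on $\mathcal M$ is a finite sum of character values, and $\chi_\lambda(\gamma)/\dim V\to0$ for non-central $\gamma$. So the Satake parameters at $\mathfrak l$ are equidistributed for Plancherel measure, and
$$\dim\mathcal M^{\rm gen}=N-o(N).\tag{10}$$

Fix a large finite set of places, containing those above $p$, the bad places and those of small norm. For squarefree $\mathfrak n$ prime to this set, let $a_{\mathfrak n}(\Pi)$ be the Dirichlet coefficient of $L(s,\Pi)$.

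**Lemma 6.1.** *For some $C$, the vectors $(a_{\mathfrak n}(\Pi))_{\mathrm N\mathfrak n\le k^C}$ attached to the distinct generic $\Pi$ in $\mathcal M$ are linearly independent.*

*Proof.* Suppose $\sum_ic_ia_{\mathfrak n}(\Pi_i)=0$ for $\mathrm N\mathfrak n\le X$, with $\max|c_i|=c_1=1$. Put
$$\Phi(s)=\sum_ic_i\sum_{\mathfrak n}a_{\mathfrak n}(\Pi_i)\,\overline{a_{\mathfrak n}(\Pi_1)}\,\mathrm N\mathfrak n^{-s}.$$
By temperedness, each inner sum is $L(s,\Pi_i\times\tilde\Pi_1)$ times an Euler product that is bounded above and below on $\operatorname{Re}s\ge\frac34$.

Let $\Pi_1$ have $t$ constituents. The term $i=1$ has a pole of order $t$ at $s=1$, and every other term has a pole of smaller order. By Brumley [Br, Theorems 3 and 5], the residue of $L(s,\pi\times\tilde\pi)$ and the values $|L(1,\pi\times\tilde\pi')|$ for $\pi\not\simeq\pi'$ are at least a fixed negative power of the analytic conductors. So the leading coefficient of $\Phi$ at $s=1$ has absolute value at least $k^{-C}$.

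Take a smooth nonzero $\phi\ge0$ supported in $(0,1)$, with Mellin transform $\hat\phi$. By hypothesis, the integral of $\Phi(s)(s-1)^{t-1}\hat\phi(s)X^s$ along $\operatorname{Re}s=2$ is zero. Move the line to $\operatorname{Re}s=\frac34$. The convexity bound and $N\le k^C$ give $k^{-C}X\le k^CX^{3/4}$. This is impossible when $X$ is a large power of $k$. ∎

**Lemma 6.2.** *Let $t_1,t_2,\dots$ be the eigenvalues of $T$ on $\mathcal M^{\rm gen}$, in order of decreasing $p$-adic absolute value. For all $j$ and all even $n$,*
$$\|\wedge^jT^n|_{\mathcal M^{\rm gen}}\|\le p^{O(Nk\log k)}|t_1\cdots t_j|^n .$$

*Proof.* Let $\mathcal L$ be the unit ball of $\mathcal M^{\rm gen}$, and $\mathcal L_\Pi$ its projection to $\mathcal M_\Pi$. The operator $T^2$ is diagonal on $\bigoplus\mathcal L_\Pi$. So it suffices to show that the determinant of $\mathcal L\subset\bigoplus\mathcal L_\Pi$ has valuation $O(Nk\log k)$.

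The space $\mathcal M$ has a model over a fixed number field $F_1$. There are Hecke operators $T_{\mathfrak n}$ over $F_1$ that preserve $\mathcal L$ and whose eigenvalues are algebraic integers $\mathrm N\mathfrak n^{\,e}a_{\mathfrak n}(\Pi)$, with $e=O(k)$.

Let $\mathcal S_i$ be the set of generic $\Pi$ with $\dim\mathcal M_\Pi\ge i$. It is stable under the Galois group of $F_1$. By Lemma 6.1 there are $|\mathcal S_i|$ ideals of norm at most $k^C$ for which the matrix of eigenvalues on $\mathcal S_i$ has nonzero determinant $\Delta_i$. Then $\Delta_i^2$ is an integer of $F_1$, and all its conjugates have size at most $\exp O(|\mathcal S_i|k\log k)$. Hence
$$v_p(\Delta_i)=O(|\mathcal S_i|\,k\log k).$$

The residue field of $\mathbf C_p$ is infinite. So we can choose $f_1,f_2,\ldots\in\mathcal L$ such that, for each $\Pi$, the first $\dim\mathcal M_\Pi$ of them project to a basis of $\mathcal L_\Pi$. Apply to $f_i$ the operators chosen for $\mathcal S_i$. The resulting vectors lie in $\mathcal L$. Their matrix in these bases is block triangular, with determinant $\prod\Delta_i$. Since $\sum|\mathcal S_i|\le N$, the lemma follows. ∎

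*Proof of Theorem 1.1.* Take $n=2\lceil\log^2k\rceil$. By (10), restriction to $\mathcal M^{\rm gen}$ shifts the indices of the singular values by $o(N)$. Proposition 5.2(b) and Lemma 6.2 give
$$\log_p|t_1\cdots t_j|\ge\tau_1+\dots+\tau_j-o(kN)-O(Nk\log k/n)$$
for $j\le(1-\epsilon)N$. The last term is $o(kN)$. The same lower bound then holds for the $j$ largest eigenvalues on all of $\mathcal M$, and Proposition 5.2(a) gives the matching upper bound.

So the Newton polygon of $T$, scaled by $N$ horizontally and by $kN$ vertically, has the same limit on $[0,1)$ as the polygon with slopes $-\tau_i$. Convergence of convex functions implies convergence of their derivatives almost everywhere. Adding $\langle\lambda,\xi\rangle$ to the valuations and applying Proposition 4.3(a) completes the proof. ∎

We end with the analogue of Gouvêa's conjecture. The number $2\langle\lambda,\xi\rangle$, which is $k-2$ for elliptic modular forms of weight $k$, equals the sum of the usual coordinates of $\lambda$ in the symplectic case and twice the first one in the orthogonal case.

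**Corollary 6.3.** *Under the hypotheses of Theorem 1.1, the proportion of slopes of $T$ that exceed $2\langle\lambda,\xi\rangle/(p+1)$ tends to zero.*

*Proof.* If $\mathcal E_\nu\ne0$, then $\lambda\le\nu+\mu-w_0\mu$. Since $-w_0\xi=\xi$, the density $D$ is supported where $(p+1)\langle x,\xi\rangle\ge\langle\lambda_\infty,\xi\rangle$. There
$$\langle\lambda_\infty-(p-1)x,\xi\rangle\le\frac{2\langle\lambda_\infty,\xi\rangle}{p+1}.$$
The limit law has no atoms, so the corollary follows from Theorem 1.1. ∎
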